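\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\Zpbar}{\overline{\mathbb Z}_p}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\BB}{\mathfrak B}
\newcommand{\rr}{\mathfrak r}
\newcommand{\nn}{\mathfrak n}
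\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\half}{\tfrac12}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\title{Non-vanishing of quadratic twists, uniformly in the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a single finite set of quadratic characters contains a twist with non-zero central value for every Hilbert newform of a given level and trivial central character, whatever its weight. Over $\Q$ this establishes the conjecture of Hoffstein--Kontorovich on the first non-vanishing twist for holomorphic forms in the weight and depth aspects, with a constant bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of even weight $k$ on $\Gamma_0(N)$. We normalise all $L$-functions so that their centre is $\half$. There are infinitely many fundamental discriminants $D$ with $L(\half,f\otimes\chi_D)\neq0$, see \cite{FH}. Let $D(f)$ be the smallest value of $|D|$ among them. By Waldspurger's theorem \cite{Wa81} these central values are essentially the squares of the Fourier coefficients of a form of half-integral weight. Since such a form cannot vanish to a very high order at a cusp, one obtains $D(f)\ll_N k$.

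Hoffstein and Kontorovich \cite{HK} asked for the true size of $D(f)$ in terms of the level and the weight. They proved a bound which is essentially linear in the level, and conjectured that an arbitrarily small power suffices. For holomorphic forms the expected estimate is thus
\begin{equation}\label{HKconj}
D(f)\ll_\varepsilon (kN)^\varepsilon .
\end{equation}
The analytic difficulty is that the family of twists with $|D|\le k^{\varepsilon}$ is far too short, compared with its conductor, for any of its moments to be computable. In this paper we approach the question $p$-adically, and we find that $D(f)$ does not grow with $k$ at all.

\subsection{Quick overview}
Let $F$ be a totally real field and let $\nn$ be a non-zero ideal of its ring of integers. By a \emph{Hilbert form} we mean a cuspidal automorphic representation $\pi$ of $\PGL_2(\A_F)$ whose archimedean components are discrete series. Its weights are even integers $k_v\geq2$, which need not be equal. A character is called quadratic if its square is trivial.

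\begin{thm}\label{main1}
Let $p$ be a prime which splits completely in $F$. There is a finite set $\XX$ of quadratic Hecke characters of $F$ with the following property. If $\pi$ is a Hilbert form of any weight, whose conductor divides $\nn p^n$ for some $n\ge0$, then $L(\half,\pi\otimes\chi)\neq0$ for some $\chi\in\XX$.
\end{thm}

For $F=\Q$ every prime $p$ is allowed. Hence $D(f)$ is bounded on the set of all newforms of all even weights and all levels $N_0p^n$, with $N_0$ and $p$ fixed. In particular \eqref{HKconj} holds on this set.

At a fixed level we may also prescribe the local behaviour of the twist. Let $S$ be a finite set of places containing the archimedean places and the divisors of $\nn$, and let $\mu=(\mu_v)_{v\in S}$ be a family of quadratic characters of the groups $F_v^\times$. We say that a quadratic Hecke character $\chi$ has \emph{type} $\mu$ if $\chi_v=\mu_v$ for all $v\in S$. If $\pi$ is unramified outside $S$, then all its twists of type $\mu$ have the same root number, which we denote by $\varepsilon(\pi,\mu)$.

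\begin{thm}\label{main2}
For every $m\geq1$ there is a finite set $\XX$ of characters of type $\mu$ with the following property. If $\pi$ is a Hilbert form of any weight, of conductor dividing $\nn$ and with $\varepsilon(\pi,\mu)=1$, then $L(\half,\pi\otimes\chi)\neq0$ for at least $m$ characters $\chi\in\XX$.
\end{thm}

Ono and Skinner \cite{OS} proved that a given newform $f$ has $\gg_f X/\log X$ non-vanishing twists with $|D|\le X$. Our third result makes this uniform in the weight. In fact, up to finitely many choices, the same discriminants work for all forms.

\begin{thm}\label{main3}
Let $N$ be odd and squarefree. There are finitely many sets $\mathcal E_1,\dots,\mathcal E_r$ of fundamental discriminants, and positive constants $C$ and $X_0$, such that
\begin{itemize}
\item[(i)] each $\mathcal E_i$ has at least $CX/\log X$ elements with $|D|\le X$, for all $X\geq X_0$;
\item[(ii)] for every newform $f$ on $\Gamma_0(N)$, of any even weight, there is an $i$ such that $L(\half,f\otimes\chi_D)\neq0$ for all $D\in\mathcal E_i$.
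\end{itemize}
\end{thm}

\begin{cor}\label{maincor}
\begin{itemize}
\item[(i)] Let $N$ be odd and squarefree. The order of vanishing at $\infty$ of a newform in Kohnen's plus space of level $4N$ is bounded independently of its half-integral weight.
\item[(ii)] Let $N\ge1$ and let $p$ be a prime. There is a finite set of fundamental discriminants such that every $\Q$-simple factor of every $J_0(Np^n)$, $n\geq0$, has Mordell--Weil rank zero after twisting by one of them.
\end{itemize}
\end{cor}

\subsection{Toric periods and the Bernstein centre}
Let us explain the argument when $[F:\Q]$ is even. In this case $\pi$ transfers to a totally definite quaternion algebra, and the forms of all weights become continuous functions on one compact $p$-adic manifold, on which $\PGL_2(\Qp)^{[F:\Q]}$ acts. By Waldspurger's theorem \cite{Wa85} the product $L(\half,\pi\otimes\chi_1)L(\half,\pi\otimes\chi_2)$ is detected by a signed sum of values of such a function. If we fix the local behaviour of $\chi_1$ and $\chi_2$ at $p$, the relevant functions are all invariant under one open subgroup $H$ of a torus. The signed sums are then elements of the module $M$ dual to the $H$-invariant functions. Neither $M$ nor these elements depend on the weight.

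The main point is that $M$ is finitely generated over a noetherian ring $R$ for which all classical forms are eigenvectors, provided that the torus is \emph{non-split} at $p$. Finitely many of the signed sums then generate all the others over $R$, so that an eigenvector killed by the former is killed by the latter. Since every form has some non-vanishing twist, Theorems \ref{main1} and \ref{main2} follow. Reducing the same argument modulo $2$ leads to Theorem \ref{main3}. When $[F:\Q]$ is odd, points are replaced by closed geodesics on a Shimura curve.

The ring $R$ comes from the centre of the category of locally admissible $p$-power torsion representations of $\PGL_2(\Qp)$, whose finiteness properties are due to Pa\v{s}k\=unas \cite{Pa13} and Pa\v{s}k\=unas--Tung \cite{PT}. It acts on Emerton's completed cohomology \cite{Em06} for formal reasons, so we need no hypothesis on residual Galois representations. The finite generation of $M$ comes down to the admissibility of irreducible mod $p$ representations on restriction to a non-split torus. Restrictions of these representations to compact and Cartan subgroups were studied by Morra, see for instance \cite{Mo}, and ramified tori also appear in recent work of Zhao--Hu \cite{ZH}. We give a short proof which covers all primes and all non-split tori, using subspaces introduced by Pa\v{s}k\=unas in \cite{Pa10}.

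The idea of interpolating these periods in the weight goes back to Hida \cite{Hi} and Stevens \cite{St}. They work with ordinary families, which contain only a bounded number of forms of given level in each weight. Kato's zeta elements have been interpolated over the whole deformation space by Nakamura \cite{Na} and Colmez--Wang \cite{CW}, and the variation of the Bloch--Kato local condition in self-dual families is described in \cite{BKNO}. We do not use these Galois-theoretic results.

\subsection{Beyond the weight and depth aspects}
Our finite sets come from the ascending chain condition, and we give no bound for their size. We do not prove \eqref{HKconj} when the set of primes dividing the level varies, and the method says nothing about Maass forms. The splitting condition on $p$ in Theorem \ref{main1} is imposed because the results of \cite{Pa13, PT} concern $\GL_2(\Qp)$.

\subsection{Overview of sections}
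In section \ref{sec_tori} we restrict mod $p$ representations to non-split tori.

In section \ref{sec_centre} we deduce the finite generation of $M$ for an arbitrary admissible representation.

In section \ref{sec_cycles} we attach elements of $M$ to cycles and linear forms on $M$ to Hilbert forms.

In section \ref{sec_global} we relate the resulting pairing to central values and prove the results stated above.

\section{Restriction to non-split tori}\label{sec_tori}

In this section $p$ is any prime and $G=\PGL_2(\Qp)$. Representations are smooth and, except in Corollary \ref{finite_inv}, have coefficients in $\Fpbar$. A representation of a compact $p$-adic Lie group is admissible if and only if its invariants under one open pro-$p$ subgroup are finite dimensional. Since the completed group algebra is noetherian, admissibility is preserved by subquotients and extensions, see \cite[\S 2.2]{Em10}.

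If $P$ is a pro-$p$ group, we write $\Phi(P)$ for the closure of $P^p[P,P]$. It is open if $P$ is topologically finitely generated.

\begin{lem}\label{frattini}
Let $Q$ be a representation of a pro-$p$ group $P$, and let $u\in P$ satisfy $\dim Q^u\le1$. Then $\dim Q^\gamma\le1$ for all $\gamma\in u\Phi(P)$.
\end{lem}

\begin{proof}
Since $Q$ is a filtered union of finite dimensional subrepresentations, we may assume that $0<\dim Q<\infty$. Choose a basis in which $P$ acts by upper triangular unipotent matrices. Such a matrix has a one-dimensional space of fixed vectors if and only if all the entries immediately above its diagonal are non-zero. Each of these entries is a continuous homomorphism $P\to(\Fpbar,+)$, hence takes the same value on $u$ and on $\gamma$.
\end{proof}

Let $K=\PGL_2(\Zp)$, let $I_1\subset K$ be the image of the group of matrices which are upper triangular unipotent modulo $p$, and put
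\[
N_0=\mat{1}{\Zp}{0}{1},\quad u=\mat1101,\quad s=\mat0110,\quad \Pi=\mat01p0,\quad t=s\Pi=\mat p001 .
\]
By \cite{BL, Br} an irreducible admissible representation of $G$ is either a subquotient of a principal series or supersingular. A supersingular representation contains an $I_1$-fixed vector $v_1$ such that $v_1$ and $v_2=\Pi v_1$ each generate an irreducible representation of $K$, see \cite[\S\S 3.2, 4.1]{Br}. The subspaces in the next lemma are those of \cite[\S 4]{Pa10}.

\begin{lem}\label{supersingular}
Let $\sigma$ be supersingular. There are $I_1$-stable subspaces $Q_1,Q_2\subset\sigma$ with $\dim Q_i^u=1$, such that for every $m\ge0$
\begin{equation}\label{cover}
\sigma=\sum_{\kappa\in K}\kappa t^{2m}(Q_1+Q_2).
\end{equation}
\end{lem}

\begin{proof}
Let $\Lambda=\Fpbar[N_0]$, so that $t\Lambda\subset\Lambda t$. An irreducible representation of $K$ is a twist of $\Sym^r$ with $r\le p-1$. Hence the one generated by $v_i$ is equal to $\Lambda sv_i$. Since $sv_1=tv_2$ and $sv_2=tv_1$, we obtain
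\begin{equation}\label{relations}
v_1\in\Lambda tv_2,\qquad v_2\in\Lambda tv_1 .
\end{equation}
Thus $v_i\in\Lambda t^2v_i$, and the spaces $\Lambda t^{2n}v_i$ increase with $n$. Let $Q_i$ be their union.

If $I_1^-$ is the lower triangular subgroup of $I_1$, then $I_1=N_0I_1^-$ and $t^{-1}I_1^-t\subset I_1^-$. It follows that $\Lambda t^{2n}v_i$ is $I_1$-stable. It is a non-zero cyclic $\Fpbar[u]$-module on which $u$ is unipotent, so its $u$-invariants form a line. Hence $\dim Q_i^u=1$.

By the Cartan decomposition $\sigma$ is spanned by the $K$-translates of the spaces $t^n\Lambda sv_1\subset\Lambda t^{n+1}v_2$, $n\geq0$. By \eqref{relations} each of these lies in $Q_1$ or in $Q_2$. This proves \eqref{cover} for $m=0$. The general case follows from $Q_i=\Lambda t^{2m}Q_i$.
\end{proof}

By a \emph{non-split torus} of $G$ we mean the image of $\Qp[Y]^\times$, where $Y\in M_2(\Qp)$ has no eigenvector in $\Qp^2$. It is a compact $p$-adic Lie group of dimension one.

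\begin{prop}\label{torus_adm}
An irreducible admissible representation $\sigma$ of $G$ remains admissible on restriction to any non-split torus $T$.
\end{prop}

\begin{proof}
The group $T$ acts simply transitively on $\mathbb P^1(\Qp)$. So a principal series restricts to the regular representation $C^\infty(T,\Fpbar)$, which is admissible. We may therefore assume that $\sigma$ is supersingular.

For $\kappa\in K$ write $\kappa^{-1}Y\kappa=\mat abcd$. We have $b\neq0$ because $Y$ has no eigenvector. By compactness of $K$ the ratios $a/b$, $c/b$, $d/b$ are bounded independently of $\kappa$. If $g=\kappa t^{2m}$, then
\[
\gamma=1+\frac{p^{2m}}{b}\,g^{-1}Yg=
\begin{pmatrix}1+p^{2m}a/b&1\\ p^{4m}c/b&1+p^{2m}d/b\end{pmatrix}
\]
defines an element of $g^{-1}Tg$. It tends to $u$ as $m\to\infty$, uniformly in $\kappa$. Fix $m$ so large that $\gamma\in u\Phi(I_1)$ for all $\kappa$.

The open pro-$p$ subgroup $T\cap gI_1g^{-1}$ of $T$ preserves $gQ_i$ and contains $g\gamma g^{-1}$. By Lemma \ref{frattini} its invariants in $gQ_i$ have dimension at most one, so $gQ_i$ is an admissible representation of this subgroup. Only finitely many distinct subspaces $gQ_i$ occur in \eqref{cover}, since $t^{2m}Q_i$ is stable under an open subgroup of $K$. Hence, as a representation of a sufficiently small open subgroup of $T$, the space $\sigma$ is a quotient of a finite direct sum of admissible representations.
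\end{proof}

\begin{cor}\label{finite_inv}
Let $\sigma$ be an admissible representation of $G$ of finite length over a finite field of characteristic $p$. If $H$ is an open subgroup of a non-split torus, then $\sigma^H$ is finite.
\end{cor}

\begin{proof}
An irreducible admissible representation over a finite field becomes a finite direct sum of irreducible representations over $\Fpbar$. Thus $\sigma\otimes\Fpbar$ has finite length, and we apply Proposition \ref{torus_adm} to its constituents.
\end{proof}

\section{The Bernstein centre}\label{sec_centre}

Let $L\subset\Qpbar$ be a finite extension of $\Qp$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F$. A smooth representation $V$ of a $p$-adic Lie group on a torsion $\OO$-module is admissible if $V^U[\varpi]$ is finite for every open subgroup $U$.

\subsection{Blocks}
Let $\mathcal A$ be the category of smooth representations of $\PGL_2(\Qp)$ on torsion $\OO$-modules which are unions of admissible subrepresentations. Each of its objects is a union of subobjects of finite length, \cite[Thm.\,2.3.8]{Em10}. The irreducible objects are partitioned into blocks $\BB$, and there is a corresponding decomposition $\mathcal A=\prod_\BB\mathcal A_\BB$, see \cite[\S 5.5]{Pa13}. The centre of $\mathcal A_\BB$ is the endomorphism ring of its identity functor. Let $J_\BB$ be an injective envelope in $\mathcal A$ of $\bigoplus_{\sigma\in\BB}\sigma$. The following theorem is proved in \cite{Pa13} for $p\geq5$, and for all $p$ in \cite{PT}, see the introduction of the latter.

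\begin{thm}[Pa\v{s}k\=unas, Pa\v{s}k\=unas--Tung]\label{PT}
Suppose that $\BB$ contains an absolutely irreducible representation. There is a complete local noetherian $\OO$-algebra $R_\BB$ with residue field $\F$, and a homomorphism from $R_\BB$ to the centre of $\mathcal A_\BB$, such that $\End_{\mathcal A}(J_\BB)$ is a finitely generated $R_\BB$-module.
\end{thm}

The ring $R_\BB$ is a pseudo-deformation ring, but we will not need this.

\begin{lem}\label{finite_length}
Let $\BB$ be as in Theorem \ref{PT}. An admissible object $\sigma$ of $\mathcal A_\BB$ which is killed by the maximal ideal of $R_\BB$ has finite length.
\end{lem}

\begin{proof}
By admissibility the socle of $\sigma$ has finite length, so $\sigma$ embeds into $J_\BB^{\oplus n}$ for some $n$. Hence $\Hom(\sigma,J_\BB)$ is a quotient of $\End(J_\BB)^{\oplus n}$. It is thus a finitely generated $R_\BB$-module killed by the maximal ideal, and so it is finite. The functor $\Hom(\cdot,J_\BB)$ is exact and kills no irreducible object of $\mathcal A_\BB$. The lengths of the finite length subobjects of $\sigma$ are therefore bounded.
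\end{proof}

\subsection{A finiteness theorem}
Let $G_p=G_1\times\dots\times G_d$ with $G_i=\PGL_2(\Qp)$. Let $T_p=T_1\times\dots\times T_d$, where $T_i\subset G_i$ is a non-split torus, and let $H$ be an open subgroup of $T_p$.

\begin{thm}\label{finiteness}
Let $V$ be an admissible representation of $G_p$ on a torsion $\OO$-module. After replacing $L$ by a finite extension, there is a ring $R$ acting on $V$ such that the following hold:
\begin{itemize}
\item[(i)] $R$ is a finite product of complete local noetherian $\OO$-algebras with residue field $\F$, and each vector of $V$ is killed by a power of its Jacobson radical $\rr$;
\item[(ii)] $R$ commutes with $G_p$ and with all $\OO[G_p]$-linear endomorphisms of $V$;
\item[(iii)] $M=\Hom_\OO(V^H,L/\OO)$ is a finitely generated $R$-module.
\end{itemize}
\end{thm}

\begin{proof}
Fix $i$. If $K'$ is a compact open subgroup of $\prod_{j\neq i}G_j$, then $V^{K'}$ is an admissible representation of $G_i$. So $V|_{G_i}$ lies in $\mathcal A$. Each isotypic component of its socle is $G_p$-stable, and hence meets $V^P[\varpi]$ non-trivially, where $P$ is a fixed open pro-$p$ subgroup of $G_p$. Thus only finitely many isomorphism classes occur in the socle, and after enlarging $L$ we may assume that they are absolutely irreducible. Then $V|_{G_i}$ has non-zero components in finitely many blocks, to each of which Theorem \ref{PT} applies. Let $R_i$ be the product of the corresponding rings $R_\BB$.

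The action of $R_i$ commutes with $G_i$ and with every $G_i$-equivariant endomorphism of $V$, in particular with $G_j$ and $R_j$ for $j\neq i$. Each vector lies in a $G_i$-subrepresentation of finite length. Such a subrepresentation has a finite endomorphism ring, so it is killed by a power of the radical of $R_i$. Hence the completed tensor product $R$ of $R_1,\dots,R_d$ over $\OO$ acts on $V$, and satisfies (i) and (ii).

By the topological Nakayama lemma, (iii) is equivalent to the finiteness of $V[\rr]^H$. To prove this we may shrink $H$ and assume that $H=H_1\times\dots\times H_d$. We claim that
\[
V_j=V[\rr]^{H_1\times\dots\times H_j}
\]
is an admissible representation of $G_{j+1}\times\dots\times G_d$. This is clear for $j=0$. Suppose that it holds for some $j<d$, and let $K'$ be a compact open subgroup of $G_{j+2}\times\dots\times G_d$. Then $V_j^{K'}$ is an admissible $G_{j+1}$-subrepresentation of $V$, killed by the radical of $R_{j+1}$. It has finite length by Lemma \ref{finite_length}. By Corollary \ref{finite_inv} its $H_{j+1}$-invariants, which are equal to $V_{j+1}^{K'}$, are finite. This proves the claim, and the case $j=d$ is the required statement.
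\end{proof}

\subsection{Eigenfunctionals}
We keep $R$ and $M$ as in Theorem \ref{finiteness}.

\begin{defi}
An $\OO$-linear map $\ell:M\to\Qpbar$ is an eigenfunctional if there is a homomorphism of $\OO$-algebras $\lambda:R\to\Zpbar$, mapping $\rr$ into the maximal ideal, such that $\ell(rx)=\lambda(r)\ell(x)$ for all $r\in R$ and $x\in M$.
\end{defi}

\begin{lem}\label{noether}
Let $(x_\alpha)_{\alpha\in A}$ be a family of elements of $M$, and let $\mathcal L$ be the set of eigenfunctionals which do not vanish on all the $x_\alpha$.
\begin{itemize}
\item[(i)] There is a finite subset $A_0\subset A$ such that, for every $\ell\in\mathcal L$, the function $\alpha\mapsto|\ell(x_\alpha)|_p$ attains its supremum on $A_0$. In particular, $\ell(x_\alpha)\neq0$ for some $\alpha\in A_0$.
\item[(ii)] Let $A(\ell)\subset A$ be the set on which this supremum is attained. As $\ell$ runs over $\mathcal L$, only finitely many different sets $A(\ell)$ occur.
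\end{itemize}
\end{lem}

\begin{proof}
Since $M$ is noetherian, the submodule $M'=\sum_\alpha Rx_\alpha$ is generated by the $x_\alpha$ with $\alpha$ in a finite set $A_0$. Part (i) follows because $\lambda$ takes values in $\Zpbar$. For (ii), rescale $\ell$ so that the supremum is $1$. Reduction modulo the maximal ideal of $\Zpbar$ gives a homomorphism $\bar\ell:M'/\rr M'\to\Fpbar$, and $A(\ell)$ is the set of $\alpha$ for which the image of $x_\alpha$ lies outside $\ker\bar\ell$. The finite group $M'/\rr M'$ has only finitely many subgroups.
\end{proof}

\section{Cycles and completed cohomology}\label{sec_cycles}

Let $F$ be totally real of degree $d$ and let $p$ be a prime which splits completely in $F$. We write $\A$, $\A_f$ and $\A_f^p$ for the adeles, the finite adeles and the finite adeles away from $p$ of $F$. Fix an isomorphism $\Qpbar\cong\C$. It identifies the places above $p$ with the real places.

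Let $q\in\{0,1\}$ be congruent to $d$ modulo $2$. Let $B$ be a quaternion algebra over $F$ which is split at all finite places and at exactly $q$ real places. From now on $G$ denotes the algebraic group $B^\times/F^\times$, so that $G_p=\prod_{v\mid p}G(F_v)\cong\PGL_2(\Qp)^d$. We fix $H\subset T_p\subset G_p$ as in section \ref{sec_centre}, and a compact open subgroup $U^p=\prod_{v\nmid p}U_v$ of $G(\A_f^p)$. Let $\Gamma\subset G(F)$ be the subgroup of elements of totally positive reduced norm. It has index $2^q$.

\subsection{Completed cohomology}
If $W$ is a $G(F)$-module and $U_p\subset G_p$ is a compact open subgroup, we let $G(F)$ act on functions $G(\A_f)/U^pU_p\to W$ by $(\gamma\varphi)(g)=\gamma\varphi(\gamma^{-1}g)$, and we put
\[
H^i(U_p,W)=H^i\bigl(\Gamma,\Fun(G(\A_f)/U^pU_p,W)\bigr),\qquad
H^i(W)=\varinjlim_{U_p}H^i(U_p,W).
\]
By Shapiro's lemma $H^i(U_p,W)$ is a finite direct sum of cohomology groups of arithmetic subgroups of $\Gamma$. For small $U_p$ it is the cohomology of the Shimura set or Shimura curve of level $U^pU_p$. The space $H^i(W)$ carries commuting actions of $G_p$, of the Hecke algebra $\mathcal H$ of $(G(\A_f^p),U^p)$, and of $G(F)/\Gamma$.

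The representation $V=H^q(L/\OO)$ of $G_p$ is admissible, \cite[\S\S 2.1, 2.2]{Em06}. We enlarge $L$ and choose $R$ and $M=\Hom_\OO(V^H,L/\OO)$ as in Theorem \ref{finiteness}. Since $H^0(L/\OO)$ is divisible, we have $V[\varpi^n]=H^q(\varpi^{-n}\OO/\OO)$. Therefore the completed cohomology is given by
\[
\widetilde H^q=\varprojlim_nH^q(\OO/\varpi^n)=\Hom_\OO(L/\OO,V),
\]
and $R$ acts on it. An element $y\in(\widetilde H^q)^H$ is a map $L/\OO\to V^H$. Composition with it defines a linear form $\ell_y:M\to\End_\OO(L/\OO)=\OO$, which satisfies $\ell_y(rx)=\ell_{ry}(x)$. By linearity we obtain $\ell_y:M\to\Qpbar$ for every $y\in(\widetilde H^q)^H\otimes_\OO\Qpbar$.

\begin{lem}\label{eigenvector}
If $y\in(\widetilde H^q)^H\otimes_\OO\Qpbar$ is an eigenvector for $R$, then $\ell_y$ is an eigenfunctional.
\end{lem}

\begin{proof}
After scaling, $y$ is a primitive vector of $\widetilde H^q\otimes_\OO\OO'$, where $\OO'$ is the ring of integers of a finite extension of $L$. Since $R$ preserves this lattice, the eigenvalues are integral. The reduction of $y$ is non-zero and is killed by a power of $\rr$, so the eigenvalues of the elements of $\rr$ are not units.
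\end{proof}

\subsection{Cycles}

\begin{defi}
An elementary cycle is a pair $(\gamma,g)\in\Gamma\times G(\A_f)$ with $g^{-1}\gamma g\in U^pH$. If $q=0$ we also require $\gamma=1$. A cycle is a finite $\Z$-linear combination of elementary cycles.
\end{defi}

If $q=1$ we represent cohomology classes by cocycles $\gamma\mapsto c(\gamma)$. If $q=0$ a class is a function $c$ on $G(\A_f)$, and we write $c(1)=c$ in order to treat both cases at once. Suppose that $U_p\supset H$. For $c\in H^q(U_p,L/\OO)$ we put
\[
\langle c,(\gamma,g)\rangle=c(\gamma)(g)\in L/\OO
\]
and extend linearly to all cycles. Coboundaries pair to zero, because $\gamma$ fixes the coset $gU^pU_p$.

If $q=0$ let $e=1$. If $q=1$, choose a prime $\mathfrak l\nmid p$ at which $U^p$ is hyperspecial and let $e=T_{\mathfrak l}^2-(\mathrm N\mathfrak l+1)^2\in\mathcal H$. In this case, by strong approximation, every $\Gamma$-invariant function on $G(\A_f)/U^pU_p$ factors through the reduced norm $G(\A_f)\to\A_f^\times/\A_f^{\times2}$, and is therefore killed by $e$. In both cases $e$ acts on the $U^p$-invariants of a Hilbert form by a non-zero scalar, since the local components of a Hilbert form are generic.

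\begin{lem}\label{cycle_class}
For every cycle $z$ there is an element $\hat z\in M$ with the following property. If $U_p\supset H$ and $c\in H^q(U_p,L/\OO)$, then the value of $\hat z$ on the image of $c$ in $V^H$ is $\langle ec,z\rangle$.
\end{lem}

\begin{proof}
The rule $c\mapsto\langle ec,z\rangle$ defines an $\OO$-linear map on $\varinjlim_{U_p\supset H}H^q(U_p,L/\OO)$. As $L/\OO$ is an injective $\OO$-module, it suffices to show that this map vanishes on the kernel of the map to $V^H$. If $q=0$ the kernel is zero.

Let $q=1$ and let $c$ be a cocycle of level $U_p$ whose class dies in $V$. Then $c(\gamma)=\gamma\varphi-\varphi$ for a function $\varphi$ of some deeper level at $p$. For $h\in U_p$ let $\varphi_h$ be the right translate of $\varphi$ by $h$. Since each $c(\gamma)$ is right $U_p$-invariant, $\varphi_h-\varphi$ is $\Gamma$-invariant, and so it is killed by $e$. Hence $e\varphi$ has level $U_p$, and $ec$ is a coboundary at level $U_p$.
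\end{proof}

\subsection{Classical forms}
Let $k=(k_v)_{v\mid p}$ be a family of even integers $k_v\geq2$, and let
\[
W_k=\bigotimes_{v\mid p}\bigl(\Sym^{k_v-2}L^2\otimes{\det}^{1-k_v/2}\bigr).
\]
This is an algebraic representation of $G_p$, and hence a $G(F)$-module. For $w\in W_k^\vee$, the rule which sends a $W_k$-valued function $\varphi$ to
\begin{equation}\label{avatar}
g\longmapsto w\bigl(g_p^{-1}\varphi(g)\bigr)
\end{equation}
is $G(F)$-equivariant. Let $W_k^\circ\subset W_k$ be a $U_p$-stable lattice. Arithmetic groups are finitely generated, so every class in $H^q(U_p,W_k)$ has a non-zero multiple represented by functions satisfying $g_p^{-1}\varphi(g)\in W_k^\circ$ for all $g$. If $w$ is integral on $W_k^\circ$, then \eqref{avatar} is $\OO$-valued. Modulo $\varpi^n$ it is right invariant under the open subgroup of $U_p$ which fixes $w$ modulo $\varpi^n$. In this way we obtain a map
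\[
j:H^q(W_k)\otimes_LW_k^\vee\longrightarrow\widetilde H^q\otimes_\OO L,
\]
which is equivariant for $G_p$, $\mathcal H$ and $G(F)/\Gamma$. It induces an isomorphism
\begin{equation}\label{emerton}
H^q(W_k)\cong\varinjlim_{U_p}\Hom_{U_p}\bigl(W_k^\vee,\widetilde H^q\otimes_\OO L\bigr).
\end{equation}
Indeed, this is the edge map of Emerton's spectral sequence \cite[Cor.\,2.2.18]{Em06}. For $q=0$ there is nothing more to say. For $q=1$ its kernel and cokernel are controlled by the cohomology of the Lie algebra of $G_p$ in degrees $1$ and $2$, with coefficients in the finite dimensional space $W_k\otimes\widetilde H^0$. These groups vanish by Whitehead's lemmas. Since $R$ commutes with $G_p$, it acts on $H^q(W_k)$ through \eqref{emerton}, in such a way that $j$ is $R$-linear.

Let $\pi$ be a Hilbert form of weight $k$. Its Jacquet--Langlands transfer $\pi^B$ to $G$ has the same finite part $\pi_f$. Let $H^q[\pi]\subset H^q(W_k)\otimes_L\C$ be the subspace on which almost all spherical Hecke operators act as they do on $\pi$. By multiplicity one and strong multiplicity one, $H^0[\pi]\cong\pi_f^{U^p}$ if $q=0$. If $q=1$, the Eichler--Shimura isomorphism shows that $H^1[\pi]$ is the sum of a holomorphic and an antiholomorphic copy of $\pi_f^{U^p}$, which are exchanged by $G(F)/\Gamma$. In both cases each eigenspace of $G(F)/\Gamma$ on $H^q[\pi]$ is isomorphic to $\pi_f^{U^p}$. We say that a class is \emph{pure} if it lies in one of these eigenspaces.

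The $T_p$-invariants of $W_k^\vee$ form a line, and we fix a generator $w_k$. A class $c\in H^q[\pi]^H$ comes from some level $U_p\supset H$. We define its period along an elementary cycle $z=(\gamma,g)$ by
\begin{equation}\label{period}
P_z(c)=w_k\bigl(g_p^{-1}\,c(\gamma)(g)\bigr),
\end{equation}
and we extend linearly in $z$. Coboundaries have period zero, because $g_p^{-1}\gamma g_p\in H$ fixes $w_k$.

\begin{prop}\label{interpolation}
Let $\pi$ be a Hilbert form of any weight and let $c\in H^q[\pi]^H$ be pure. There is an eigenfunctional $\ell$ on $M$ such that $P_z(c)=\ell(\hat z)$ for all cycles $z$.
\end{prop}

\begin{proof}
We may assume that $c\neq0$. By Theorem \ref{finiteness} (ii) the ring $R$ commutes with $G_p$, $\mathcal H$ and $G(F)/\Gamma$. So it preserves the eigenspace containing $c$. This eigenspace is admissible, and irreducible under the joint action of $G_p$ and $\mathcal H$. By Schur's lemma $R$ acts on it by a character. Thus $y=j(c\otimes w_k)$ is an $H$-invariant eigenvector of $R$, and $\ell_y$ is an eigenfunctional by Lemma \ref{eigenvector}.

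We claim that $\ell_y(\hat z)=P_z(ec)$. Both sides make sense for all classes of a level $U_p\supset H$, and they are linear in $c$ and in $w_k$. So we may assume that $c$ and $w_k$ are integral in the sense explained after \eqref{avatar}. Let $c'$ be the $\OO$-valued cocycle obtained by applying \eqref{avatar} to $c$, with $w=w_k$. The level of $\varpi^{-n}c'\bmod\OO$ contains $H$, since $H$ fixes $w_k$. Lemma \ref{cycle_class} gives
\[
\varpi^{-n}\ell_y(\hat z)\equiv\langle\varpi^{-n}ec',z\rangle\equiv\varpi^{-n}P_z(ec)\pmod\OO
\]
for all $n$, which proves the claim. It remains to divide $\ell_y$ by the non-zero scalar by which $e$ acts on $H^q[\pi]$.
\end{proof}

\section{Global applications}\label{sec_global}

\subsection{Toric periods}\label{sec_toric}
We keep the notation of section \ref{sec_cycles}. Write $T_p=\prod_{v\mid p}E_v^\times/F_v^\times$, where $E_v\subset M_2(F_v)$ is a quadratic field extension of $F_v$, and take for $H$ the open subgroup of squares in $T_p$.

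Let $\chi_1,\chi_2$ be quadratic Hecke characters, and suppose that $\chi_1\chi_2$ cuts out a quadratic extension $E/F$ with the following properties:
\begin{itemize}
\item $E\otimes_FF_v\cong E_v$ for all $v\mid p$;
\item a real place splits in $E$ if and only if it splits $B$.
\end{itemize}
Choose an embedding of $E$ into $B$, and let $T=E^\times/F^\times\subset G$ be the resulting torus. The character $\Omega=\chi_1\circ\mathrm N_{E/F}$ of $T(F)\backslash T(\A)$ is quadratic. For a Hilbert form $\pi$ consider the linear form
\[
I_\Omega(\phi)=\int_{T(F)\backslash T(\A)}\phi(\tau)\Omega(\tau)\,d\tau,\qquad\phi\in\pi^B .
\]
For a place $v$ and a quadratic character $\nu$ of $F_v^\times$ put
\[
s_v(\pi,\nu)=\nu(-1)\,\varepsilon(\half,\pi_v\otimes\nu)\in\{\pm1\}.
\]
If $v$ is finite and $\pi_v$ is unramified, then $s_v(\pi,\nu)=1$ for all $\nu$. If $v$ is real, then $s_v(\pi,\mathrm{sgn})=-s_v(\pi,1)$. For a quadratic Hecke character $\chi$, the root number of $\pi\otimes\chi$ is $\prod_vs_v(\pi,\chi_v)$.

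\begin{thm}[Waldspurger, Tunnell, Saito]\label{waldspurger}
The form $I_\Omega$ is non-zero on $\pi^B$ if and only if $L(\half,\pi\otimes\chi_1)L(\half,\pi\otimes\chi_2)\neq0$ and $s_v(\pi,\chi_{1,v})=s_v(\pi,\chi_{2,v})$ for all finite places $v$.
\end{thm}

This is \cite[Thm.\,2]{Wa85}, combined with the criterion of \cite{Tu, Sa} for the existence of the local linear forms. At the real places the criterion is satisfied because of our assumption on $E$.

We now express $I_\Omega$ in terms of cycles. Choose $a\in G_p$ which conjugates $T_p$ to $\prod_{v\mid p}T(F_v)$. For $g^p\in G(\A_f^p)$ put $g=(g^p,a)\in G(\A_f)$. Let $T(F)^+=T(F)\cap\Gamma$. Choose a compact open subgroup $U_T$ of $T(\A_f)$, contained in $gU^pHg^{-1}$ and in the kernel of $\Omega$, and so small that $T(F)^+\cap U_T$ is torsion-free. By Dirichlet's unit theorem the latter group is free abelian of rank $q$. Let $\gamma$ be a generator of it. We define a cycle by
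\begin{equation}\label{toric_cycle}
z(\chi_1,\chi_2,g^p)=\sum_\tau\Omega(\tau)\,(\gamma,\tau g),
\end{equation}
where $\tau$ runs over representatives of the finite set $T(F)^+\backslash T(\A_f)/U_T$. None of these choices involves $\pi$ or its weight.

\begin{lem}\label{comparison}
Let $\pi$ be a Hilbert form with $\pi_f^{U^p}\neq0$. Then $I_\Omega$ is non-zero on $\pi^B$ if and only if there are $g^p\in G(\A_f^p)$ and a pure class $c\in H^q[\pi]^H$ with $P_{z(\chi_1,\chi_2,g^p)}(c)\neq0$.
\end{lem}

\begin{proof}
Every class in $H^q[\pi]^H$ is a sum of pure $H$-invariant classes, so we may ignore purity. Write $z$ for the cycle \eqref{toric_cycle}. The linear form $w'=aw_k$ is fixed by $\prod_{v\mid p}T(F_v)$, and hence
\begin{equation}\label{unfolded}
P_z(c)=\sum_\tau\Omega(\tau)\,w'\bigl(c(\gamma)(\tau g)\bigr).
\end{equation}
We now view $W_k\otimes\C$ as a representation of $G(F\otimes\R)$. Since $w'$ is fixed by $T(F)$, it is a product $\otimes_vw'_v$ of non-zero $T(F_v)$-invariant linear forms over the real places. At a place where $B$ ramifies, $\pi^B_v$ is the dual of the corresponding factor of $W_k\otimes\C$, and we put $x_v=w'_v\in\pi_v^B$. If $q=1$ and $v_0$ is the split real place, we identify $G(F_{v_0})$ with $\PGL_2(\R)$ in such a way that $T$ is diagonal, and we let $x_{v_0}$ be a holomorphic lowest weight vector. Put $x_\infty=\otimes_vx_v$.

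For $x\in\pi_f^{U^pH}$ let $c_x\in H^q[\pi]^H$ be the corresponding class, taken to be holomorphic if $q=1$. We claim that
\begin{equation}\label{period_formula}
P_z(c_x)=C\cdot I_\Omega(x_\infty\otimes gx)\quad\text{with }C\neq0 .
\end{equation}
If $q=0$, the automorphic form attached to $x_\infty\otimes x$ is $(h_\infty,h)\mapsto w'(h_\infty^{-1}c_x(h))$, and \eqref{period_formula} is a restatement of \eqref{unfolded}.

Let $q=1$ and $k_0=k_{v_0}$. The vector $x$ corresponds to a family of holomorphic functions $f(\cdot,h)$ on the upper half plane, indexed by $h\in G(\A_f)$, with values in the product of the factors of $W_k\otimes\C$ away from $v_0$. The Eichler--Shimura cocycle is
\[
c_x(\gamma)(h)=\int_i^{\gamma i}f(\zeta,h)(\zeta X+Y)^{k_0-2}\,d\zeta .
\]
Let $f_1$ be the scalar function obtained by applying $\otimes_{v\neq v_0}w'_v$ to $f$. The form $w'_{v_0}$ is a multiple of the coefficient of $(XY)^{k_0/2-1}$. Writing $\gamma i=\rho i$, we see that $w'(c_x(\gamma)(h))$ is a fixed non-zero multiple of
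\[
\int_1^\rho y^{k_0/2}f_1(iy,h)\,\frac{dy}{y}.
\]
The integrand is the value at $(\mathrm{diag}(y,1),h)$ of the automorphic form attached to $x_\infty\otimes x$. We have $T(F)\backslash T(\A)=T(F)^+\backslash(T(F\otimes\R)^\circ\times T(\A_f))$. So taking $h=\tau g$ and summing over $\tau$ gives \eqref{period_formula}. The same computation applies to antiholomorphic classes, with a highest weight vector in place of $x_{v_0}$. In particular, if $I_\Omega=0$ then all the periods vanish.

Conversely, suppose that $I_\Omega\neq0$. At each real place the space of continuous $(T(F_v),\Omega_v)$-equivariant linear forms on the smooth vectors of $\pi_v^B$ is one-dimensional, see \cite{SZ} for the split place. A generator is non-zero on $x_v$. This is clear when $G(F_v)$ is compact. At $v_0$ a generator is the Mellin transform in the Kirillov model, whose value on $x_{v_0}$ is a non-zero multiple of $\int_0^\infty y^{k_0/2}e^{-2\pi y}\,dy/y$. It follows that $x\mapsto I_\Omega(x_\infty\otimes x)$ is a non-zero linear form on $\pi_f$. It is invariant under the compact group $aHa^{-1}$, which consists of squares in $T(\A_f)$. By averaging, it is non-zero on $a\pi_f^H$. By irreducibility this space is spanned by the vectors $(g^p,a)x$ with $g^p\in G(\A_f^p)$ and $x\in\pi_f^{U^pH}$. We conclude by \eqref{period_formula}.
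\end{proof}

\subsection{Main result}
Let $S$ be a finite set of places of $F$ containing those dividing $\nn p\infty$, and let $\mu=(\mu_v)_{v\in S}$ be a family of local quadratic characters. If $\pi$ is unramified outside $S$, then $\varepsilon(\pi,\mu)=\prod_{v\in S}s_v(\pi,\mu_v)$. We will use the following result, which concerns one form at a time.

\begin{thm}[{Friedberg--Hoffstein, \cite[Thm.\,B]{FH}}]\label{FH}
If $\pi$ is unramified outside $S$ and $\varepsilon(\pi,\mu)=1$, then $L(\half,\pi\otimes\chi)\neq0$ for infinitely many quadratic Hecke characters $\chi$ of type $\mu$.
\end{thm}

\begin{defi}
We say that $\mu$ is adapted to $\pi$ if $\varepsilon(\pi,\mu)=1$ and if, for every $v\mid p$, there is a quadratic character $\mu_v'\neq\mu_v$ with $s_v(\pi,\mu_v')=s_v(\pi,\mu_v)$.
\end{defi}

\begin{thm}\label{general}
For every $m\geq1$ there is a finite set $\XX$ of characters of type $\mu$ with the following property. Let $\pi$ be a Hilbert form whose conductor divides $\nn p^n$ for some $n$, and suppose that $\mu$ is adapted to $\pi$. Then $L(\half,\pi\otimes\chi)\neq0$ for at least $m$ characters $\chi\in\XX$.
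\end{thm}

\begin{proof}
It suffices to treat the case $m=1$ with the additional requirement that $\XX$ be disjoint from a given finite set $\mathcal Y$. The general case then follows by taking a union of $m$ pairwise disjoint sets.

Given $\pi$, we define a second family $\mu'=(\mu'_v)_{v\in S}$. At $v\mid p$ we take a character as in the definition above. At the real places where $B$ ramifies we take $\mu'_v=\mu_v\cdot\mathrm{sgn}$. At the remaining places of $S$ we take $\mu'_v=\mu_v$. Since $B$ ramifies at an even number of real places, $\varepsilon(\pi,\mu')=\varepsilon(\pi,\mu)=1$. There are finitely many possibilities for $\mu'$, so we may fix one and consider only the forms $\pi$ which lead to it.

For $v\mid p$ let $E_v$ be the quadratic field extension cut out by $\mu_v\mu'_v$, and define $T_p$ and $H$ as in subsection \ref{sec_toric}. Let $U^p$ be the prime-to-$p$ part of the subgroup of $\Gamma_0(\nn)$-type, so that $\pi_f^{U^p}\neq0$ for all the forms under consideration. This determines $R$ and $M$.

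Let $A$ be the set of triples $\alpha=(\chi_1,\chi_2,g^p)$, where $\chi_1\notin\mathcal Y$ has type $\mu$, $\chi_2$ has type $\mu'$, and $g^p\in G(\A_f^p)$. The pair $(\chi_1,\chi_2)$ satisfies the conditions of subsection \ref{sec_toric}, so each $\alpha$ gives a cycle $z_\alpha$ by \eqref{toric_cycle}. Apply Lemma \ref{noether} (i) to the elements $\hat z_\alpha\in M$. We obtain a finite subset $A_0\subset A$, and we let $\XX$ be the set of first components of its elements.

Let $\pi$ be one of our forms. By Theorem \ref{FH} there are characters $\chi_1\notin\mathcal Y$ of type $\mu$ and $\chi_2$ of type $\mu'$ for which both central values are non-zero. We have $s_v(\pi,\chi_{1,v})=s_v(\pi,\chi_{2,v})$ at the finite places of $S$ by construction, and at the other finite places because $\pi_v$ is unramified. By Theorem \ref{waldspurger} and Lemma \ref{comparison} there are $\alpha\in A$ and a pure class $c\in H^q[\pi]^H$ with $P_{z_\alpha}(c)\neq0$.

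By Proposition \ref{interpolation} the periods of $c$ are the values of an eigenfunctional. Hence $P_{z_\beta}(c)\neq0$ for some $\beta=(\psi_1,\psi_2,h^p)\in A_0$. Applying Lemma \ref{comparison} and Theorem \ref{waldspurger} in the opposite direction to the pair $(\psi_1,\psi_2)$, we obtain $L(\half,\pi\otimes\psi_1)\neq0$, with $\psi_1\in\XX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $S$ be the set of places dividing $\nn p\infty$. There are finitely many families $\mu$, so by Theorem \ref{general} it is enough to find one adapted to a given $\pi$. For $v\mid p$ the group $F_v^\times$ has at least four quadratic characters. Two of them have the same sign $s_v(\pi,\cdot)$, and we let $\mu_v$ be one of these two. Choose the other components arbitrarily. If $\varepsilon(\pi,\mu)=-1$, change $\mu_v$ at one real place.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
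Choose a prime $p$ which splits completely in $F$ and lies under no place of $S$. Add the places $v\mid p$ to $S$, with $\mu_v=1$. At these places $\pi_v$ is unramified, so $s_v(\pi,\nu)=1$ for every $\nu$. The extended family is therefore adapted to every $\pi$ in the statement, and we apply Theorem \ref{general}.
\end{proof}

\subsection{Modular curves}
Let $F=\Q$, so that $G=\PGL_2$ and $q=1$. Let $p=2$, let $N$ be odd and squarefree, and let $U^p$ be of $\Gamma_0(N)$-type. In this subsection $f=\sum a_f(n)\mathrm q^n$ is a newform of weight $2k$ on $\Gamma_0(N)$, with Atkin--Lehner signs $\epsilon_l$ at the primes $l\mid N$. Put $\delta=(-1)^k$. There are finitely many possibilities for $\delta$ and the $\epsilon_l$, and we fix them. For $b\in\{1,5\}$ let $\DD_b$ be the set of fundamental discriminants $D$ such that
\[
\delta D>0,\qquad D\equiv b\pmod 8,\qquad \chi_D(l)=\epsilon_l\ \text{ for all } l\mid N .
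\]
The twists of $f$ by these discriminants have root number $1$.

Let $\sum c(n)\mathrm q^n$ be the newform of weight $k+\half$ in Kohnen's plus space of level $4N$ which corresponds to $f$, normalised to have real coefficients \cite{Ko82}. We use three results of Kohnen, see \cite{Ko82} and \cite[Thm.\,3, Cor.\,1]{Ko85}.
\begin{itemize}
\item[(K1)] If $D\in\DD_5$ and $m$ is prime to $2N$, then $c(|D|m^2)$ is the product of $c(|D|)$ and a $\Z$-linear combination of the algebraic integers $a_f(n)$, $n\mid m$.
\item[(K2)] If $D\in\DD_1\cup\DD_5$, then $c(|D|)\neq0$ if and only if $L(\half,f\otimes\chi_D)\neq0$.
\item[(K3)] There is a constant $C_f\neq0$ such that for all $D\in\DD_5$ and $D'\in\DD_1$
\[
\sum_Q\omega_D(Q)\int_{i}^{\gamma_Qi}f(\zeta)\,Q(\zeta,1)^{k-1}\,d\zeta=C_f\,c(|D|)\,c(|D'|).
\]
\end{itemize}
In (K3), $Q$ runs over representatives of the $\Gamma_0(N)$-classes of integral binary quadratic forms of discriminant $DD'$ with first coefficient divisible by $N$. The function $\omega_D$ is the genus character, with values in $\{0,\pm1\}$, and $\gamma_Q$ is the generator of the stabiliser of $Q$ in $\Gamma_0(N)/\{\pm1\}$ given by the orientation of $Q$.

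By Theorem \ref{FH} and (K2), the function $D\mapsto c(|D|)$ is not identically zero on $\DD_b$. Using our fixed isomorphism $\C\cong\overline{\Q}_2$, let $\DD_b(f)\subset\DD_b$ be the set on which its $2$-adic absolute value attains its supremum.

\begin{prop}\label{patterns}
The set $\DD_5(f)$ is non-empty. As $f$ runs over the newforms of level $N$ of all weights, with the given signs, only finitely many different sets $\DD_5(f)$ occur.
\end{prop}

\begin{proof}
We identify $W_{2k}^\vee$ with the space of binary forms of degree $2k-2$, the action being twisted by a power of the determinant so that scalars act trivially. Let $Q_0=X^2+XY+Y^2$. Its stabiliser in $\PGL_2(\Q_2)$ is a non-split torus contained in $\PGL_2(\Z_2)$. We take it for both $T_p$ and $H$, and we take $w_{2k}=Q_0^{k-1}$.

Let $(D,D')\in\DD_5\times\DD_1$ and $\Delta=DD'$. Since $\Delta\equiv5\pmod8$, we may choose $u_\Delta\in\Z_2^\times$ with $-3u_\Delta^2=\Delta$. An integral form $Q$ of discriminant $\Delta$ makes $\Z_2^2$ into a free module of rank one over the ring of integers of the unramified quadratic extension of $\Q_2$. Hence $Q=\pm u_\Delta\,a_QQ_0$ for some $a_Q\in\PGL_2(\Z_2)$. We may take the sign to be $+$, because $\mat0110$ sends $Q_0$ to $-Q_0$. Let $g_Q\in G(\A_f)$ have component $a_Q$ at $2$ and $1$ elsewhere. Then $g_Q^{-1}\gamma_Qg_Q\in U^pH$, and we obtain a cycle
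\[
z_{D,D'}=\sum_Q\omega_D(Q)\,(\gamma_Q,g_Q),
\]
which does not depend on $f$ or on $k$.

Let $\pi$ be generated by $f$. The $\PGL_2(\Z_2)$-invariants of $H^1[\pi]$ form a plane, spanned by the Eichler--Shimura class $c_f$ of $f$ and by its complex conjugate. Since $a_Qw_{2k}=u_\Delta^{1-k}Q^{k-1}$, formula \eqref{period} and (K3) give, for the appropriate normalisation of $c_f$,
\[
P_{z_{D,D'}}(c_f)=u_\Delta^{1-k}\,C_f\,c(|D|)\,c(|D'|).
\]
The forms $Q$ and the numbers $c(n)$ are real, so the conjugate class satisfies the same formula with $\overline{C}_f$ in place of $C_f$. The plane is spanned by pure classes, and thus one of them satisfies this formula with some non-zero constant. Let $\ell$ be the eigenfunctional attached to it by Proposition \ref{interpolation}.

We apply Lemma \ref{noether} to the family of elements $\hat z_{D,D'}$, indexed by $A=\DD_5\times\DD_1$. Since $u_\Delta$ is a unit, we have $A(\ell)=\DD_5(f)\times\DD_1(f)$. Part (i) of the lemma shows that this set is non-empty, and part (ii) shows that it takes finitely many values.
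\end{proof}

The next lemma concerns a single form. Its proof is the argument of Ono and Skinner \cite{OS}, which we recall because we need the conclusion for the particular set $\DD_5(f)$.

\begin{lem}\label{onoskinner}
For large $X$ the set $\DD_5(f)$ has $\gg_fX/\log X$ elements with $|D|\le X$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the set of $n\geq1$ such that $\delta n\equiv5\pmod8$ and $\bigl(\frac{\delta n}{l}\bigr)=\epsilon_l$ for all $l\mid N$. Its elements are the integers $|D|m^2$ with $D\in\DD_5$ and $m$ prime to $2N$. Choose $D_0\in\DD_5(f)$ and put
\[
h=c(|D_0|)^{-1}\sum_{n\in\mathcal N}c(n)\mathrm q^n .
\]
By (K1) the coefficients of $h$ are $2$-adic integers. The set $\mathcal N$ is a union of residue classes modulo $8N$, so $h$ is a cusp form of weight $k+\half$ on $\Gamma_1(N')$, for some power $N'$ of $2N$. Let $\theta=\sum_{n\in\Z}\mathrm q^{n^2}$. Then $h\theta=\sum b(n)\mathrm q^n$ is a cusp form of integral weight $k+1$ on $\Gamma_1(N')$, and it is congruent to $h$ modulo $2$.

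As $D_0\equiv5\pmod8$, we have $|D_0|>1$. So we may write $|D_0|=l_0n_1$ with $l_0$ a prime not dividing $2Nn_1$. Write $h\theta$ as a finite sum of eigenforms $\sum_nb_i(n)\mathrm q^n$ for the Hecke operators $T_l$, $l\nmid2N$, with eigenvalues $\lambda_i(l)$. For every prime $l\nmid2Nn_1$ we have
\[
b(ln_1)=\sum_i\lambda_i(l)\,b_i(n_1).
\]
By Deligne's theorem $\lambda_i(l)$ is the trace of Frobenius in a continuous $2$-adic Galois representation unramified outside $2N$. By Chebotarev's theorem there is a set of primes $l$ of positive density for which all the $\lambda_i(l)$ are so close to the $\lambda_i(l_0)$ that $b(ln_1)\equiv b(l_0n_1)\equiv1\pmod2$. For these primes the coefficient of $h$ at the squarefree integer $ln_1$ is a unit. This forces $ln_1\in\mathcal N$ and $\delta ln_1\in\DD_5(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\mathcal E_1,\dots,\mathcal E_r$ be the sets $\DD_5(f)$ which occur, for all choices of $\delta$ and of the signs $\epsilon_l$. They are finite in number by Proposition \ref{patterns}, and they satisfy (ii) by (K2). For each $i$ choose one form $f_i$ with $\mathcal E_i=\DD_5(f_i)$. Lemma \ref{onoskinner}, applied to the finitely many forms $f_1,\dots,f_r$, gives (i).
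\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
For (i), choose an element $D_i$ in each of the sets $\mathcal E_i$ above. Every newform in Kohnen's plus space has a non-zero coefficient at one of the integers $|D_i|$.

For (ii), a simple factor of $J_0(Np^n)$ is isogenous to the abelian variety $A_f$ attached to a newform $f$ of weight $2$ and level dividing $Np^n$. By Theorem \ref{main1} we have $L(\half,f\otimes\chi_D)\neq0$ for some $D$ in a fixed finite set. By Shimura's algebraicity theorem the same holds for all Galois conjugates of $f$. The twist of $A_f$ by $\chi_D$ then has finitely many rational points by \cite[Cor.\,14.3]{Ka}.
\end{proof}

\end{document}
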